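# MIXED TATE MOTIVES OVER $\mathbb Z$ AND MODULI SPACES $\overline{\mathcal M}_{0,n}$

Claude

*Autonomous unpublished manuscript*

**Contents**

1 Introduction and summary

2 Geometry of $\overline{\mathcal M}_{0,S}$ and divisors $A$, $B$

3 Arrangements of diagonals

4 Mixed Tate motives

## 1 Introduction and summary

**1. Motives and moduli spaces.** Let $A$ and $B$ be unions of irreducible boundary divisors of $\overline{\mathcal M}_{0,n+3}$ without a common component. Goncharov and Manin [GM] proved that
$$H^n(\overline{\mathcal M}_{0,n+3}-A,\ B-A\cap B)\tag{1}$$
belongs to the category $\mathrm{MT}(\mathbb Z)$ of mixed Tate motives unramified over $\mathbb Z$, with rational coefficients. Their main theorem exhibits every multiple $\zeta$-value as a period of such a motive.

We prove the converse (Theorem 4.1):

*For every $M\in\mathrm{MT}(\mathbb Z)$ and every sufficiently large $r$, there exist $n,A,B$ such that the motive (1) is isomorphic to $M(-r)$.*

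So, up to Tate twist, the motives (1) are exactly the mixed Tate motives over $\mathbb Z$. No passage to a subquotient or direct summand is needed.

Brown showed that the periods of (1) are expressible through multiple $\zeta$-values [B1], and that motivic multiple $\zeta$-values generate $\mathrm{MT}(\mathbb Z)$ [B2]. Hence every object of $\mathrm{MT}(\mathbb Z)$ is a subquotient of a sum of twists of motives (1). This leaves open what the motives (1) themselves can be.

The question arises in irrationality proofs, which require motives with few periods. In [B3, §1.4] Brown asks whether weight graded pieces of (1) can be made to vanish at will, and he obtains motives of rank two for $\zeta(2)$ and $\zeta(3)$. For $\zeta(5)$ the smallest example I know has rank three [BZ]. Dupont computes the graded pieces for a class of related arrangements [Du1], and separates odd from even $\zeta$-values by an involution [Du2]. Our theorem shows that, up to twist, there is no restriction either on the graded pieces or on the extensions between them.

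**2. A sketch of the construction.** There are three steps.

*From a motive to a kernel* (Chapter 4). We consider top relative homology groups of arrangements of hyperplanes $t_a=t_b$ and $t_a=\text{const}$, with their obvious maps. Kernels of linear combinations of such maps form a Tannakian category once the objects of rank one are inverted. Its group acts on $\pi_1(\mathbf P^1-\{0,1,\infty\})$ through the Grothendieck–Teichmüller group. By Brown's theorem and the recent proof of the Deligne–Drinfeld conjecture [O], this is the motivic Galois group. Consequently a twist of $M$ is one of these kernels.

*From a kernel to one arrangement* (Chapter 3). We rewrite the kernel as the solution space of a linear system on a single arrangement. Each equation says that a linear combination of cycles has no boundary on a given diagonal.

*From a linear system to two divisors* (Chapter 2). We encode the coefficients of the system in the choice of boundary divisors, and its solution space becomes the lowest cohomology group of a pair. Adding further labeled points moves this group to the middle degree.

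The first step follows Nori's method of cellular complexes [N], [HM], and uses the construction of the motivic fundamental group in [DG] and Ihara's description of stable derivations [Ih]. The encoding of coefficients by sums of three terms is in the spirit of von Staudt's constructions.

**3. The simplest example.** Let $m\ge3$ be odd, and let $K_m$ be the non-split extension of $\mathbb Q(-m)$ by $\mathbb Q(0)$. We obtain motives (1) of rank two isomorphic to $K_m(-r)$, with period matrix
$$(2\pi i)^r\begin{pmatrix}1&\zeta(m)\\0&(2\pi i)^m\end{pmatrix}.$$
More generally, the smallest motive carrying a given motivic multiple $\zeta$-value has a twist of the form (1). The method does not give $r=0$; see the last subsection.

*Conventions.* Homology and cohomology have rational coefficients. We write $H^i(Y,B)$ for $H^i(Y,Y\cap B)$. All computations take place in mixed Hodge structures, using [S] for the operations on sheaves. We use Artin's vanishing theorem in the form given in [BBD, §4.1].

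## 2 Geometry of $\overline{\mathcal M}_{0,S}$ and divisors $A$, $B$

**1. Reminder on moduli spaces.** The boundary of $\overline{\mathcal M}_{0,S}$ has normal crossings, and its components correspond to partitions of $S$ into two parts with at least two elements each [Kn]. Forgetting one label gives the universal curve. A forgetful map sends each open stratum onto an open stratum and is topologically locally trivial over it, compatibly with the stratification.

A *coloring* is a pair $(A,B)$ of unions of boundary divisors without a common component. The remaining boundary divisors are called *free*. Put $H^i(A,B)=H^i(\overline{\mathcal M}_{0,S}-A,B)$. With $d=|S|-3$, Poincaré duality reads
$$H^i(A,B)^\vee\cong H^{2d-i}(B,A)(d).\tag{2}$$
We call a coloring *linear* if there are labels $x,z\in S$ separated by the partition of every free divisor.

**2. Changing the degree.**

**Lemma 2.1.** *Let $(A,B)$ be a linear coloring of $\overline{\mathcal M}_{0,S}$. Then $\overline{\mathcal M}_{0,S\sqcup\{w\}}$ has linear colorings $(A',B')$ and $(A'',B'')$ such that, for all $i$,*
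$$H^{i+2}(A',B')\cong H^i(A,B)(-1),\qquad H^i(A'',B'')\cong H^i(A,B).$$

**Proof.** Let $\pi$ forget $w$, and put $A'=\pi^{-1}(A)$. Let $B'$ consist of $\pi^{-1}(B)$, the section $w=z$, and the divisors $I\,|\,I'\cup\{w\}$, where $I|I'$ is free, $x\in I$ and $z\in I'$. The free divisors upstairs are the other sections and the other lifts $I\cup\{w\}\,|\,I'$. All of them separate $w$ from $z$.

Let $U$ and $U'$ be the complements of $A\cup B$ and $A'\cup B'$. A curve parametrized by $U$ is a chain with $x$ and $z$ on the end components. The fiber of $U'\to U$ is the component containing $x$, with its node removed, or with $z$ removed if the curve is smooth. Thus $U'\to U$ is smooth with fibers $\mathbf A^1$, and $R\pi_!\mathbb Q_{U'}=\mathbb Q_U(-1)[-2]$. Since $\pi$ is proper, the first isomorphism follows.

For the second, apply this construction to $(B,A)$ and use (2). ∎

**3. Systems of boundary equations.** Let $F=\{0,1,\dots,k\}$ with $k\ge1$, and let $F^+=F\cup\{\infty\}\subset\mathbf P^1$. These are the *marked points*. Let $R$ be a set of $n$ *variables*, and put $S=R\sqcup F^+$. Write $t_a$, $a\in R$, for the coordinates on $(\mathbf P^1)^R$, and put $t_b=b$ for $b\in F^+$.

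A *pair* is a subset $e=\{a,b\}\subset S$ not contained in $F^+$. It defines a *diagonal* $H_e=\{t_a=t_b\}$. A *diagonal complement* is an **affine** open subset $X\subset(\mathbf P^1)^R$ obtained by removing some diagonals.

For each remaining pair $e$, the intersection $X_e=X\cap H_e$ is a diagonal complement with one variable fewer. Let $\partial X$ be the union of the $X_e$, and put
$$C(X)=H_n(X,\partial X).$$
Taking the part of the boundary that lies on $X_e$ gives a map $\partial_e:C(X)\to C(X_e)$.

**Lemma 2.2.** *Let $X_Z$ be the union of the $X_e$ for $e$ in a set $Z$ of remaining pairs. Then $H_n(X,X_Z)$ maps isomorphically onto $\bigcap_{e\notin Z}\ker\partial_e\subset C(X)$.*

**Proof.** The homology of an affine variety relative to a closed subvariety vanishes above its dimension. So $H_n(\partial X,X_Z)=0$, and $H_n(X,X_Z)$ is the kernel of $C(X)\to H_{n-1}(\partial X,X_Z)$. The last group injects into $\bigoplus_{e\notin Z}C(X_e)$, because the pairwise intersections of the $X_e$ are affine of dimension at most $n-2$. ∎

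A *system* on $X$ consists of a finite dimensional $\mathbb Q$-vector space $E$, finitely many remaining pairs $e_j$, and linear forms $\lambda_j\in E^\vee$. Its *solution space* is the mixed Hodge structure
$$N=\{c\in C(X)\otimes E\ :\ (\partial_{e_j}\otimes\lambda_j)c=0\ \text{ for all }j\}.\tag{3}$$

Let $\mathcal B$ be the group of compactly supported homeomorphisms of $\mathbb C$ that fix every non-negative integer. It acts on $X(\mathbb C)$ coordinatewise, and hence on the vector space $N$. This action factors through the surjection $\mathcal B\to\pi_1(\mathcal M_{0,F^+})$, and is the monodromy obtained by moving the marked points.

**Proposition 2.3.** *If $\mathcal B$ acts trivially on $N$, there is a linear coloring of a moduli space of dimension at least $n+1$ such that $H^i(A,B)=0$ for $i\le n$ and $H^{n+1}(A,B)\cong N(-n-1)$.*

**4. Proof of Proposition 2.3.**

*The coefficients.* We may assume that $E$ is the subspace of some $\mathbb Q^J$ defined by equations
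$$\sum_{j\in T}s_j=0,\qquad T\in\Sigma,\tag{4}$$
where $\Sigma$ is a family of non-empty subsets of $J$, and that every $\lambda_j$ is a coordinate function.

Indeed, rescale the $\lambda_j$ to have integer coordinates in a basis of $E^\vee$. Let $\Lambda$ be the set of integer points of a symmetric cube containing these forms and the basis. Take $J=\Lambda\times\{1,2,3\}$, with the equations
$$s_{0,i}=0,\qquad s_{\alpha,1}+s_{\beta,2}+s_{\gamma,3}=0\quad\text{whenever }\alpha+\beta+\gamma=0.$$
They force $s_{\alpha,i}$ to be independent of $i$ and additive in $\alpha$. So their solutions form a copy of $E$.

The system now reads $(\partial_e\otimes s_j)c=0$ for $j\in J_e$, where $J_e\subset J$ is a subset attached to each remaining pair $e$.

*Passage to cohomology.* For $S'\supset F^+$, let $\overline X_{S'}$ be the fiber of $\overline{\mathcal M}_{0,S'}\to\overline{\mathcal M}_{0,F^+}$ over the point given by the marked points. It is smooth and projective with normal crossing boundary. The boundary divisors are the $D_I$ with $I\subset S'$, $|I|\ge2$ and $|I\cap F^+|\le1$. Two of them meet exactly when the subsets are nested or disjoint.

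The map $\overline X_S\to(\mathbf P^1)^R$ is proper, and is an isomorphism away from the diagonals. Let $B_0$ be the preimage of the complement of $X$, and let $A_0$ be the union of the other boundary divisors. Excision and duality give
$$C(X)=H_n(\overline X_S-B_0,A_0)\cong P(n),\qquad P:=H^n(\overline X_S-A_0,B_0).$$
The same construction on $D_e$ gives $C(X_e)\cong P_e(n-1)$. Up to sign, $\partial_e$ becomes the residue $\mathrm{Res}_e:P\to P_e(-1)$.

For any local system $\mathcal L$ on $X-\partial X$, duality and Artin's theorem on $X$ give
$$H^p(\overline X_S-A_0,B_0;\mathcal L)=0\qquad(p<n).\tag{5}$$
The same holds on $D_e$ for $p<n-1$.

*The coloring.* Put $S'=S\sqcup J\sqcup\{x,y,z\}$, and let $\pi:\overline X_{S'}\to\overline X_S$ be the forgetful map. Set
$$B=\pi^{-1}(B_0)\cup D_{\{x,y\}}.$$
Declare the following divisors free:

- $(\alpha)$ $D_{\{x\}\cup T}$, where $T\in\Sigma$ or $T$ is a one-element subset of $S$;
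- $(\beta)$ $D_{e\cup\{x,y\}\cup J_e}$, where $e$ is a remaining pair.

Let $A$ be the union of all other boundary divisors. Every free divisor separates $x$ from $z$. A divisor of type $(\alpha)$ maps onto $\overline X_S$ and does not meet $D_{\{x,y\}}$. A divisor of type $(\beta)$ maps onto $D_e$ and meets no other divisor of that type.

*The strata.* Stratify $\overline X_{S'}-A$ by the set of free divisors through a point. Let $Y$ be a stratum and $\overline Y$ its closure in $\overline X_{S'}$. Then $\pi(\overline Y)$ is $\overline X_S$ or some $D_e$.

Over the open stratum of $\pi(\overline Y)$, the cohomology groups of the fibers of the pair $(Y,D_{\{x,y\}})$ form local systems $\mathcal L^q$. Consider the sheaf on $Y$ that computes $H^*(Y,B)$. Since the boundary has normal crossings, its derived direct image on $\overline Y$ vanishes along $\pi^{-1}(B_0)$. Proper base change therefore gives a spectral sequence
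$$H^p(\pi(\overline Y)-A_0,B_0;\mathcal L^q)\Longrightarrow H^{p+q}(Y,B).\tag{6}$$
When $\pi(\overline Y)=D_e$, the component $D_e$ itself is omitted from $A_0$ here. By (5), $H^i(Y,B)=0$ for $i<n-1$ on every stratum.

To treat codimensions zero and one, introduce the cross-ratios
$$g_j=\frac{(t_y-t_j)(t_x-t_z)}{(t_y-t_z)(t_x-t_j)},\qquad j\in S\cup J.$$
They equal $1$ on $D_{\{x,y\}}$. Write $[g_j]$ for the relative cohomology class of $d\log g_j$.

(i) *The open stratum $Y_0$.* Forgetting $y$ represents each fiber as a bundle of punctured lines over a connected base. The punctures are indexed by $S\cup J\cup\{z\}$, and $t_y=t_x$ is a section. Hence $\mathcal L^0=0$, and $\mathcal L^1$ is constant with basis $[g_j]$. So $H^i(Y_0,B)=0$ for $i\le n$, and we have an isomorphism
$$P\otimes\mathbb Q^{S\cup J}(-1)\xrightarrow{\ \sim\ }H^{n+1}(Y_0,B),\qquad \xi\otimes s\mapsto\pi^*\xi\cup\sum_js_j[g_j].\tag{7}$$

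(ii) *$\overline Y$ is of type $(\alpha)$.* The fibers are connected and miss $D_{\{x,y\}}$. So $H^i(Y,B)=0$ for $i<n$, and $\pi^*$ identifies $P$ with $H^n(Y,B)$. The order of $g_j$ along $\overline Y$ is $-1$ for $j\in T$, and $0$ otherwise. The residue of (7) is therefore $\pm\big(\sum_{j\in T}s_j\big)\xi$.

(iii) *$\overline Y$ is of type $(\beta)$.* Now $y$ moves on the component carrying $e$, $x$ and $J_e$. As in (i), $\mathcal L^0=0$, and $\mathcal L^1$ has the basis $[g_j]$, $j\in e\cup J_e$. The other $g_j$ restrict to $1$. So $H^i(Y,B)=0$ for $i<n$, and $H^n(Y,B)=P_e\otimes\mathbb Q^{e\cup J_e}(-1)$. Every $g_j$ is a unit at the generic point of $\overline Y$. The residue of (7) is therefore $\pm\mathrm{Res}_e\,\xi\otimes(s_j)_{j\in e\cup J_e}$.

*The residue sequence.* In the Gysin spectral sequence for $H^*(\overline X_{S'}-A,B)$, a stratum of codimension $c$ contributes $H^{i-2c}(Y,B)(-c)$ in degree $i$. The contributions start in degree at least $n+1$ for $c=0$, at least $n+2$ for $c=1$, and at least $n+3$ for $c\ge2$.

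Hence the cohomology vanishes in degrees $\le n$, and in degree $n+1$ it is the common kernel of the residues in (ii) and (iii). Those in (ii) cut $\mathbb Q^{S\cup J}$ down to $E$, by (4). Those in (iii) impose the system. Thus
$$H^{n+1}(\overline X_{S'}-A,B)\cong N(-n-1).\tag{8}$$

*Moving the marked points.* Color $\overline{\mathcal M}_{0,S'}$ using the same partitions for $B$ and for the free divisors, and put all other boundary divisors into $A$. This coloring is linear. The pair $(\overline{\mathcal M}_{0,S'}-A,B)$ is topologically locally trivial over $\mathcal M_{0,F^+}$, with the fiber just studied.

By the Leray spectral sequence, its cohomology vanishes in degrees $\le n$, and in degree $n+1$ restricts isomorphically onto the monodromy invariants of (8). The isomorphism (8) is defined in families, so these invariants are all of $N(-n-1)$. ∎

## 3 Arrangements of diagonals

**1. Elementary maps.** In this chapter any non-negative integer may serve as a marked point. Let $W$ be a finite set of variables, and let $\Gamma$ and $Z$ be finite sets of pairs in $W\sqcup\mathbb Z_{\ge0}$. Put
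$$X_\Gamma=\mathbf A^W-\bigcup_{e\in\Gamma}H_e,\qquad C(\Gamma,Z)=H_{|W|}\Big(X_\Gamma,\ \bigcup_{e\in Z}H_e\Big).$$
We call $\Gamma$ a *graph* on $W$, and $X_\Gamma$ a *graph space*.

If $e\notin\Gamma$, eliminating a variable in $e$ identifies $X_\Gamma\cap H_e$ with a graph space $X_{\Gamma/e}$. Let $Z/e$ denote the traces on it of the other diagonals of $Z$. The *elementary maps* are:

- (a) the natural maps $C(\Gamma,Z)\to C(\Gamma',Z')$ for $\Gamma\supset\Gamma'$ and $Z\subset Z'$;
- (b) the isomorphisms induced by bijections of sets of variables;
- (c) the boundary maps $\partial_e:C(\Gamma,Z)\to C(\Gamma/e,Z/e)$ for $e\in Z-\Gamma$.

They are morphisms of mixed Hodge structures and commute with $\mathcal B$.

Let $\mathcal E$ be the category whose objects are finite formal sums of the $C(\Gamma,Z)$. Its morphisms are matrices of $\mathbb Q$-linear combinations of composites of elementary maps.

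**Proposition 3.1.** *Let $f$ be a morphism of $\mathcal E$. Some Tate twist of $\ker f$ is isomorphic to the solution space of a system (3), compatibly with $\mathcal B$.*

**2. Definable maps.** Fix a diagonal complement $X$. Consider equations in unknowns $c_i\in C(X)$ of the two forms
$$\sum\lambda_ic_i=0,\qquad\partial_e\Big(\sum\lambda_ic_i\Big)=0,\qquad\lambda_i\in\mathbb Q.$$
Any finite set of such equations is a system; those of the first form specify $E$.

Call a subspace of $C(X)^m$ *definable* if it is the bijective image of such a solution space under a projection that forgets some unknowns. A linear map between definable subspaces is *definable* if its graph is.

Definable maps are closed under composition, linear combination, direct sum, and inversion of bijections. Their restrictions to definable subspaces are definable, and so are their kernels. In each case one joins the relevant systems and notes that the auxiliary unknowns remain uniquely determined.

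So it suffices to find one $X$ in which all objects used in an expression for $f$ embed as definable subspaces, after a common twist, with all the elementary maps used being definable.

Choose $F=\{0,\dots,k\}$, $k\ge1$, containing all marked points that occur. Choose a set $V$ of $\nu$ variables, larger than all sets of variables that occur, and regard those sets as subsets of $V$. For a graph on $W\subset V$ write $C(\Gamma)=C(X_\Gamma)$, using all pairs in $W\cup F$.

By Lemma 2.2, $C(\Gamma,Z)$ is a common kernel of maps $\partial_e$ on $C(\Gamma)$. It is therefore enough to treat the groups $C(\Gamma)$ and the elementary maps between them.

**3. The common arrangement.** Give each $a\in V$ a new variable $a'$, its *companion*. For $b\in F$, let $b'$ be a fixed element of $F-\{b\}$. Give each $b\in V\cup F$ a set of $3|V\cup F|$ new variables, called *leaves* with *root* $b$. Let $L$ be the set of all leaves, and let $r(s)$ be the root of a leaf $s$.

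Define $X$ by the conditions
$$t_a\ne\infty,\quad t_{a'}\ne\infty,\quad t_{a'}\ne t_a\quad(a\in V),\qquad t_s\ne t_{r(s)}\quad(s\in L).$$
The functions $t_a$, $t_{a'}-t_a$ and $u_s=(t_s-t_{r(s)})^{-1}$ identify $X$ with $\mathbf A^V\times\mathbf G_m^V\times\mathbf A^L$. In particular, $X$ is affine.

An *encoding* $\varepsilon$ assigns to each leaf $s$ a *target* $\varepsilon(s)$, which is either $r(s)'$ or an element of $V\cup F$ other than $r(s)$. In the first case the leaf is *idle*.

Put $f_s=t_{\varepsilon(s)}-t_{r(s)}$. The locus in $\mathbf A^V\times\mathbf G_m^V$ where no $f_s$ vanishes is $X_{\Gamma_\varepsilon}\times\mathbf G_m^V$ for a graph $\Gamma_\varepsilon$ on $V$. The diagonals of $\{s,\infty\}$ and $\{s,\varepsilon(s)\}$ have the equations $u_s=0$ and $u_sf_s=1$.

Define
$$\iota_\varepsilon:C(\Gamma_\varepsilon)(\nu)\longrightarrow C(X)$$
as follows. Multiply a cycle by the fundamental class of the compact torus in $\mathbf G_m^V$. Then let each $u_s$ run over the segment from $0$ to $1/f_s$.

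**Lemma 3.2.** *(i) The map $\iota_\varepsilon$ is an injective morphism of mixed Hodge structures. It commutes with $\mathcal B$, and its image is definable.*

*(ii) Let $e\notin\Gamma_\varepsilon$ be a pair in $V\cup F$. Then $\partial_e\iota_\varepsilon=\pm\iota^e_\varepsilon\partial_e$, where $\iota^e_\varepsilon:C(\Gamma_\varepsilon/e)(\nu)\to C(X_e)$ is injective and depends only on the restrictions of the $f_s$ to $X_e$.*

*(iii) Let $\varepsilon_0$ be the restriction of $\varepsilon$ to $L-\{s\}$. Up to sign, $\partial_{\{s,\infty\}}\iota_\varepsilon$ is the natural map to $C(\Gamma_{\varepsilon_0})(\nu)$, followed by an injection depending only on $\varepsilon_0$.*

**Proof.** Let $Y'\subset Y$ be a closed subvariety and $h$ a regular function on $Y$. The pair $(Y\times\mathbf A^1,\ Y'\times\mathbf A^1\cup\{u=0\})$ is acyclic. So the boundary on $\{uh=1\}$ gives an isomorphism
$$H_{i+1}\big(Y\times\mathbf A^1,\ Y'\times\mathbf A^1\cup\{u=0\}\cup\{uh=1\}\big)\cong H_i(Y-\{h=0\},\,Y').$$
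Its inverse sweeps a cycle from $u=0$ to $u=1/h$.

Apply this to each leaf in turn, and use the Künneth formula in top degree. We find that $\iota_\varepsilon$ is an isomorphism onto $H_{\dim X}(X,X_Z)$, where $Z$ consists of the pairs in $V\cup F$ and the pairs $\{s,\infty\}$ and $\{s,\varepsilon(s)\}$. Its inverse is an iterated boundary map followed by the Künneth isomorphism. Together with Lemma 2.2, this proves (i).

The same construction on $X_e$ gives the injection $\iota_\varepsilon^e$. On $X_{\{s,\infty\}}$, which is $X$ with the leaf $s$ omitted, it gives the injection in (iii). Both formulas follow by taking the boundary of a swept chain. ∎

**4. Proof of Proposition 3.1.** Call an encoding *small* if at most $|V\cup F|$ leaves at each root are not idle. Every graph on $V$ has a small encoding. We embed $C(\Gamma)(\nu)$ by any such encoding, and suppress the twist from now on.

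*Maps (a), and independence of the encoding.* Suppose that $\varepsilon'$ is obtained from an encoding $\varepsilon$ by making one leaf $s$ idle. By Lemma 3.2(iii), the equation
$$\partial_{\{s,\infty\}}(\iota_\varepsilon c-\iota_{\varepsilon'}c')=0$$
says that $c'$ is the image of $c$ in $C(\Gamma_{\varepsilon'})$. So this map is definable.

Now let $\varepsilon,\varepsilon'$ be small, with $\Gamma_\varepsilon\supset\Gamma_{\varepsilon'}$. Choose an encoding $\varepsilon''$ of $\Gamma_\varepsilon$ that uses only leaves idle in both. Superposing encodings and then making leaves idle gives definable maps
$$C(\Gamma_\varepsilon)\xleftarrow{\sim}C(\Gamma_{\varepsilon\cup\varepsilon''})\xrightarrow{\sim}C(\Gamma_{\varepsilon''})\xleftarrow{\sim}C(\Gamma_{\varepsilon''\cup\varepsilon'})\to C(\Gamma_{\varepsilon'}).$$
Hence maps of type (a) are definable, and the choice of encoding is immaterial.

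*Fewer variables.* For a graph $\Gamma$ on $W\subset V$, let $\widetilde\Gamma$ be the same set of pairs regarded as a graph on $V$. Embed $C(\Gamma)$ in $C(\widetilde\Gamma)$ by
$$c\mapsto\widetilde c=c\times[0,1]^{V-W}.$$
The image is $C(\widetilde\Gamma,Z)$, where $Z$ consists of the pairs in $W\cup F$ and the pairs $\{a,0\},\{a,1\}$ for $a\in V-W$. It is definable by Lemmas 2.2 and 3.2(ii). These embeddings commute with maps of type (a).

*Maps (c).* Let $e=\{a,b\}\notin\Gamma$ with $a\in W$. Regard $\Gamma'=\Gamma/e$ as a graph on $W-\{a\}$. Choose $o\in\{0,1\}$ different from $b$.

For $c'\in C(\Gamma')$, let $\widehat c\,'\in C(\widetilde{\Gamma'})$ be defined like $\widetilde c\,'$, except that $t_a$ runs from $o$ to $t_b$. By the acyclicity argument of Lemma 3.2, the classes $\widehat c\,'$ form a group $C(\widetilde{\Gamma'},Z)$, in which the only pairs of $Z$ containing $a$ are $\{a,o\}$ and $\{a,b\}$. This subspace is definable. Moreover, $c'$ is recovered, up to a fixed sign, by applying $\partial_{\{a,o\}}$ to either $\widetilde c\,'$ or $\widehat c\,'$. So $\widetilde c\,'\mapsto\widehat c\,'$ is definable, by Lemma 3.2(ii).

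Choose a small encoding $\varepsilon$ of $\widetilde\Gamma$ in which all leaves with root $a$ are idle. Thus every pair containing $a$ is encoded from its other end. Replacing the target $a$ by $b$ throughout gives a small encoding $\varepsilon'$ of $\widetilde{\Gamma'}$.

The functions $f_s$ for $\varepsilon$ and $\varepsilon'$ agree on $X_e$. By Lemma 3.2(ii), with the appropriate sign,
$$\partial_e(\iota_\varepsilon\widetilde c\pm\iota_{\varepsilon'}\widehat c\,')=0\iff\partial_ec=c'.$$
Thus $\partial_e$ is definable.

*Maps (b).* Since $|W|<\nu$, every bijection from $W$ to a subset of $V$ is a composite of steps that rename one variable $a$ as an unused variable $a_1$.

For such a step, let $\Gamma^+$ be $\Gamma$ regarded as a graph on $W\cup\{a_1\}$, and let $e=\{a,a_1\}$. Sweeping $t_{a_1}$ from $0$ to $t_a$ identifies $C(\Gamma)$ with the subspace of $C(\Gamma^+)$ killed by all $\partial_{\{a_1,b\}}$ with $b\ne0,a$. This subspace is definable, and $\partial_e$ maps it bijectively onto $C(\Gamma^+/e)$.

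We may eliminate either $a_1$ or $a$ from $\Gamma^+/e$, and both resulting bijections are definable by the previous step. The inverse of one followed by the other is the required renaming. ∎

## 4 Mixed Tate motives

**1. Motivic background.** We use the following results.

(I) The Hodge realization embeds $\mathrm{MT}(\mathbb Z)$ into mixed Hodge structures as a full tensor subcategory closed under subquotients [DG, §2]. Thus the Tannakian group $G_{\rm Hdg}$ of mixed Hodge structures surjects onto the group $G_{\rm mot}$ of $\mathrm{MT}(\mathbb Z)$; we use the Betti fiber functor. The group $G_{\rm mot}$ is an extension of $\mathbf G_m$ by a pro-unipotent group. The graded Lie algebra $\mathfrak u$ of the latter is free, with one generator in each odd degree $\ge3$.

(II) The unipotent fundamental groupoid of $\mathbf P^1-\{0,1,\infty\}$ at the standard tangential base points is defined in $\mathrm{MT}(\mathbb Z)$ [DG]. The Lie algebra $\mathfrak u$ acts on $\mathrm{Lie}(e_0,e_1)$ by derivations
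$$D_\psi:\quad e_0\mapsto0,\qquad e_1\mapsto[e_1,\psi],$$
and the resulting map $\mathfrak u\to\mathrm{Lie}(e_0,e_1)$, given by $\psi$, is injective [B2]. An inner derivation killing $e_0$ is a multiple of $\mathrm{ad}\,e_0$. So $G_{\rm mot}$ embeds into the group of outer automorphisms of the unipotent fundamental group.

(III) Let $\mathfrak p_m$ be the graded Lie algebra with generators $x_{ij}=x_{ji}$, $1\le i\ne j\le m$, and relations $\sum_jx_{ij}=0$ and $[x_{ij},x_{kl}]=0$ for distinct indices. It is the graded Lie algebra of $\pi_1(\mathcal M_{0,m})$. The $x_{ij}$ with fixed $i$ generate an ideal $\mathfrak f_i$, which is free on any $m-2$ of them, and $\mathfrak p_m/\mathfrak f_i=\mathfrak p_{m-1}$.

A derivation $D$ is *special* if $Dx_{ij}\in[x_{ij},\mathfrak p_m]$ for all $i,j$. Suppose that $D$ is a special derivation of $\mathfrak p_5$ of positive degree whose outer class is $S_5$-invariant. Then it induces on $\mathfrak p_4=\mathrm{Lie}(e_0,e_1)$ the outer class of some $D_\psi$ with $\psi$ in Drinfeld's Lie algebra $\mathfrak{grt}_1$ [Ih], [Dr].

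(IV) In each degree, the dimension of $\mathfrak{grt}_1$ is at most that of the free Lie algebra with one generator in each odd degree $\ge3$. This is the upper bound in the Deligne–Drinfeld conjecture, proved in [O]. See [W, Theorem 1.1], [H] and [ES] for shorter proofs.

**2. The main theorem.**

**Theorem 4.1.** *Let $M\in\mathrm{MT}(\mathbb Z)$. For every sufficiently large integer $r$ there exist $n$ and a coloring $(A,B)$ of $\overline{\mathcal M}_{0,n+3}$ such that*
$$H^n(\overline{\mathcal M}_{0,n+3}-A,\ B-A\cap B)\cong M(-r)$$
*in $\mathrm{MT}(\mathbb Z)$, and the cohomology of this pair vanishes in all degrees below $n$.*

The remaining ingredient is the following.

**Proposition 4.2.** *Some Tate twist of the Hodge realization of $M$ is isomorphic to the kernel $N$ of a morphism of $\mathcal E$, with $\mathcal B$ acting trivially on $N$.*

**Deduction of the Theorem.** By Propositions 4.2, 3.1 and 2.3, there is a linear coloring in some dimension $d$ whose cohomology vanishes below some degree $i\le d$, and equals a twist of $M$ in degree $i$.

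For $q\ge0$, apply the first operation of Lemma 2.1 exactly $d-i+q$ times and the second $q$ times. The degree and the dimension both become $2d-i+2q$, and the group is twisted by $-(d-i+q)$. So all sufficiently large $r$ occur.

The resulting group is the Hodge realization of an object of $\mathrm{MT}(\mathbb Z)$, by [GM]. By (I), the isomorphism comes from one of motives. ∎

The next four subsections prove Proposition 4.2.

**3. A Tannakian category.** The Künneth formula in top degree gives
$$C(\Gamma,Z)\otimes C(\Gamma',Z')=C(\Gamma\sqcup\Gamma',Z\sqcup Z').$$
Up to sign, the tensor product of an elementary map with an identity is elementary, and the interchange of factors is of type (b). So $\mathcal E$ is a symmetric tensor category.

Let $\mathcal K$ have as objects the kernels of morphisms of $\mathcal E$. Its morphisms $N\to N'$ are the linear maps $hg^{-1}$, where $g:N''\to N$ and $h:N''\to N'$ are restrictions of morphisms of $\mathcal E$ to an object $N''$ of $\mathcal K$, and $g$ is bijective.

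Fiber products of such restrictions are again kernels of morphisms of $\mathcal E$. Hence $\mathcal K$ is an additive category, it has kernels computed in vector spaces, and its bijective morphisms are invertible. It is closed under tensor products, since $\ker f\otimes\ker f'$ is the common kernel of $f\otimes1$ and $1\otimes f'$.

Let $\mathcal T$ be obtained from $\mathcal K$ by inverting the objects of rank one. Its objects are the $N\otimes L^{-1}$ with $N,L\in\mathcal K$ and $\dim L=1$. Its morphisms are the linear maps that become morphisms of $\mathcal K$ after tensoring with a suitable object of rank one.

**Lemma 4.3.** *The category $\mathcal T$ is neutral Tannakian over $\mathbb Q$.*

**Proof.** It has kernels, and its bijective morphisms are invertible. Let $N\in\mathcal K$ have rank $m\ge1$. Its exterior powers lie in $\mathcal K$, as kernels of idempotents. The natural maps
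$$\Lambda^{m-1}N\otimes N\to\Lambda^mN\to N\otimes\Lambda^{m-1}N,$$
suitably normalized, make $\Lambda^{m-1}N\otimes(\Lambda^mN)^{-1}$ a dual of $N$. The required identities can be checked in vector spaces.

So $\mathcal T$ is rigid. By duality it has cokernels, also computed in vector spaces. The map from coimage to image is bijective, and hence invertible. Thus $\mathcal T$ is abelian, with a faithful exact tensor functor to vector spaces. ∎

Let $G$ be the Tannakian group of $\mathcal T$. The Hodge structures and the action of $\mathcal B$ give homomorphisms $G_{\rm Hdg}\to G$ and $\mathcal B\to G(\mathbb Q)$.

**4. Fundamental groups in $\mathcal T$.** The following is a version of the basic lemma of Beilinson and Nori [N].

**Lemma 4.4.** *Let $|W|=d$. Suppose that there are $d(d+1)/2$ marked points $m$ that lie in no pair of $\Gamma$ and satisfy $\{a,m\}\in Z$ for all $a\in W$. Then the homology of $X_\Gamma$ relative to the diagonals of $Z$ is concentrated in degree $d$.*

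**Proof.** It vanishes above degree $d$ because $X_\Gamma$ is affine. Choose $d$ of the given points and index them as $m_a$, $a\in W$. First delete from $Z$ all pairs $\{b,m_a\}$ with $b\ne a$.

Let $\mathcal F$ be the derived direct image on $(\mathbf P^1)^W$ of the sheaf computing the resulting relative cohomology. Then $\mathcal F[d]$ is perverse, because the open embeddings involved are affine.

Near a point with $t_a=m_a$, all other diagonals involved are invariant under simultaneous translation of the coordinates whose value is $m_a$. This local product structure shows that $\mathcal F$ vanishes along $t_a=m_a$. So the relative cohomology is $H^*_c\big(\prod_a(\mathbf P^1-\{m_a\}),\mathcal F\big)$. By Artin's theorem it vanishes below degree $d$.

Now restore the deleted diagonals one at a time. Each is a graph space of dimension $d-1$, which satisfies the hypothesis with the $d(d-1)/2$ unused points. Induction on $d$ and the exact sequence of a triple finish the proof. ∎

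A *coordinate map* between graph spaces is a map each of whose components is a coordinate or a marked point. Consider a finite complex of graph spaces whose differentials are linear combinations of coordinate maps.

Take $F$ large, and filter each space by the dimension of intersections of diagonals. Each intersection is a graph space. Its graph involves the original marked points and at most one more for each eliminated variable, so Lemma 4.4 applies to it. The homology of the complex is therefore computed by cellular chains, which are sums of groups $C(\Gamma)$. This computation respects Hodge structures, as in [HM], and the action of $\mathcal B$.

The cellular differential is a sum of maps of type (c). A coordinate map preserves the filtrations. On an intersection whose dimension it preserves, it is an open embedding, and induces a composite of maps (a) and (b). Enlarging $F$ and taking products of cells are also given by elementary maps.

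It follows that the homology groups of such complexes are objects of $\mathcal T$, functorially and compatibly with the Künneth isomorphisms.

Apply this to the cosimplicial path space of a graph space, with endpoints whose coordinates are marked points. Its terms are powers of the space, and its coface maps are coordinate maps. The zeroth cohomology is the ring of functions on the unipotent path torsor [DG, §3]. Multiplication and composition of paths are induced by shuffles and deconcatenation, hence by coordinate maps and Künneth isomorphisms.

Consequently *$G$ acts on these unipotent fundamental groupoids, compatibly with coordinate maps.* This action restricts to the usual Hodge structure on $G_{\rm Hdg}$, and to the topological action on $\mathcal B$.

**5. Special derivations.**

**Lemma 4.5.** *Let $D$ be a derivation of $\mathfrak p_6\otimes\mathbb C$ of positive degree that preserves $\mathfrak f_i$. Then $Dx_{ij}\in[x_{ij},\mathfrak p_6\otimes\mathbb C]$ for all $j$.*

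**Proof.** We work over $\mathbb C$ and take $i=1$, $j=2$. Put $z=x_{12}$ and $a=Dz\in\mathfrak f_1$. Let $\mathcal U$ be the enveloping algebra of $\mathfrak f_1$.

The $x_{kl}$ with $k,l\ge3$ commute with $z$ and generate $\mathfrak p_6/\mathfrak f_1$. Hence $[z,\mathfrak p_6]=[z,\mathfrak f_1]$. Applying $D$ to $[z,x_{kl}]=0$, we see that the class $\bar a\in\mathcal U/[z,\mathcal U]$ is killed by every $\mathrm{ad}\,x_{kl}$ with $k,l\ge3$.

Use the free generators $z$, $x_{15}$, $w=x_{13}+x_{14}$ and $y=x_{13}$. The derivation $\theta=\mathrm{ad}\,x_{34}$ kills the first three and sends $y$ to $[y,w]$. Put $\mathcal U_0=\mathbb C\langle z,x_{15},w\rangle$. The part of $\mathcal U$ of degree $d\ge1$ in $y$ is $\mathcal U_0^{\otimes(d+1)}$.

On the first tensor factor, let $\alpha$ be left multiplication by $z$, and let $\beta$ be right multiplication by $w$. This factor is free over $\mathbb C[\alpha,\beta]$, with a basis of words that neither begin with $z$ nor end with $w$. So the part of degree $d$ has the form $\mathbb C[\alpha,\beta]\otimes Q$, and on it
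$$\mathrm{ad}\,z=\alpha-\varphi,\qquad\theta=-\beta+\varphi',$$
where $\varphi$ and $\varphi'$ act on $Q$. The cokernel of $\mathrm{ad}\,z$ is $\mathbb C[\beta]\otimes Q$, and $\theta$ is injective on it.

Hence $\bar a$ comes from $\mathcal U_0=\mathbb C\langle z,x_{15},x_{16}\rangle$. In the free generators $z,x_{13},x_{15},x_{16}$, it thus has degree zero in $x_{13}$. Using $x_{45}$ and $x_{46}$ in place of $x_{34}$ gives the same for $x_{15}$ and $x_{16}$. Therefore $a\in\mathbb C[z]+[z,\mathcal U]$.

Apply the $\mathrm{ad}$-equivariant Poincaré–Birkhoff–Witt projection $\mathcal U\to\mathfrak f_1$. It kills $z^m$ for $m\ge2$, and $a$ has degree at least two. So $a\in[z,\mathfrak f_1]$. ∎

**6. Proof of Proposition 4.2.** Let $Y$ be the graph space of five distinct points of $\mathbf A^1$. Let $\Pi$ be its unipotent fundamental group at $(0,1,2,3,4)$. The maps
$$Y\to\mathcal M_{0,5}\to\mathcal M_{0,4}=\mathbf P^1-\{0,1,\infty\}$$
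give a quotient $\Pi\to\Pi_4$. We claim that *$G$ preserves its kernel, and that the image of $G$ in $\mathrm{Out}(\Pi_4)$ is $G_{\rm mot}$.*

The outer action of $G_{\rm Hdg}$ on $\Pi_4$ does not depend on the base point, ordinary or tangential. By (II), its image is $G_{\rm mot}$. It remains to bound the image of $G$, which we may do over $\mathbb C$.

The Deligne splitting of mixed Hodge structures gives a cocharacter $\chi:\mathbf G_m\to G_{\mathbb C}$. It identifies $\mathrm{Lie}\,\Pi$ with the completion of its associated graded Lie algebra. The latter has generators $x_{ij}$, $i,j\le5$, and its quotient by the center is $\mathfrak p_6$, the label $6$ standing for $\infty$.

The ten projections of $Y$ to the space of two distinct points identify $H_1(Y)$ with a sum of ten copies of one object of rank one. So $G$ acts on $H_1(Y)$ by scalars. Its image in $\mathrm{Aut}(\Pi)$ is therefore the semidirect product of $\chi(\mathbf G_m)$ and a pro-unipotent group. The Lie algebra of that group is topologically spanned by homogeneous derivations of positive degree. Let $D$ be one of them.

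Forgetting a point is a coordinate map. So the derivation that $D$ induces on $\mathfrak p_6$ preserves $\mathfrak f_1,\dots,\mathfrak f_5$, and it is special by Lemma 4.5. It therefore descends to special derivations of $\mathfrak p_6/\mathfrak f_6=\mathfrak p_5$ and of $\mathfrak p_4$. This proves that $G$ preserves the kernel of $\Pi\to\Pi_4$.

A permutation $\sigma\in S_5$ is also a coordinate map. Join the base point to its image under $\sigma$ by the point of the unipotent path torsor fixed by $\chi$. Then $\sigma$ induces a graded automorphism of $\mathrm{Lie}\,\Pi$, which permutes the generators. Since $G$ acts on the whole groupoid, it commutes with this automorphism up to inner automorphisms. So the outer class of $D$ is $S_5$-invariant.

By (III), the class induced on $\mathfrak p_4$ comes from $\mathfrak{grt}_1$. Thus the graded Lie algebra of the unipotent part of the image of $G$ lies between $\mathfrak u\otimes\mathbb C$ and $\mathfrak{grt}_1\otimes\mathbb C$. By (I) and (IV), all three coincide. This proves the claim.

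We obtain a surjection $G\to G_{\rm mot}$ extending $G_{\rm Hdg}\to G_{\rm mot}$. Pulling back $M$ along it gives an object $N\otimes L^{-1}$ of $\mathcal T$ whose Hodge structure is that of $M$.

Every element of $\mathcal B$ is isotopic to the identity of $\mathbb C$, if the marked points are allowed to move. So it acts on $\Pi$ by an inner automorphism, and acts trivially on $N\otimes L^{-1}$. It preserves a lattice in $L$, and hence acts on $L$ by $\pm1$.

Replacing $(N,L)$ by $(N\otimes L,L^{\otimes2})$, we may assume that $\mathcal B$ acts trivially on $L$, and therefore on $N$. A mixed Hodge structure of rank one is a Tate structure, so $N$ is a twist of $M$. This proves Proposition 4.2 and Theorem 4.1. ∎

**7. Concluding remarks.** The dimension $n$ cannot be bounded in terms of the rank and weights of $M$, since each moduli space has only finitely many colorings. For example, there are infinitely many motives with graded pieces $\mathbb Q(0),\mathbb Q(-3),\mathbb Q(-5),\mathbb Q(-8)$. They are distinguished by the ratio of the two composites of the generators of $\mathfrak u$ in degrees $3$ and $5$.

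Some twist is necessary in general, because the weights of (1) are non-negative. I do not know whether this is the only restriction. The construction introduces twists in Lemmas 2.1, 3.2 and 4.3 and in Proposition 2.3, so it does not settle Brown's vanishing problem for motives with a part of weight zero.

**Problem.** *Is every object of $\mathrm{MT}(\mathbb Z)$ with non-negative weights isomorphic to a motive (1)? In particular, is $K_5$?*
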